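\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
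\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\sN}{\mathsf N}
\newcommand{\sd}{\mathsf d}
\newcommand{\scc}{\mathsf c}
\newcommand{\sg}{\mathsf g}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Exponential mixing for cubic SNLS]{Exponential mixing for the 3D damped cubic nonlinear Schr\"odinger equation with typical degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove exponential mixing for the defocusing damped cubic Schr\"odinger equation on the three-dimensional torus driven by $m\ge2$ real Brownian motions. The result holds for every positive damping and for almost every choice of the smooth noise profiles, with respect to an explicit Gaussian measure of full support. For one Brownian motion it holds on a set of profiles of positive measure. For every saturating smooth forcing we improve the known polynomial rate to $\exp(-ct^{1/4})$. Both rates hold in the $p$-Wasserstein distance of $H^1$ for all finite $p$.

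At time $t$ the proof compensates a number of modes that grows like a power of $t$, at a cost that is subexponential in $t$. It combines a Malliavin estimate with explicit dependence on the bracket length and the fact that short brackets of typical profiles already resolve very high frequencies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Damped and randomly driven Schr\"odinger equations are basic models of stationary wave turbulence \cite{ZLF}. Energy enters through a few spatial profiles, is redistributed by four-wave interactions, and is removed by friction. A stationary statistical description is useful only if the system forgets its initial state, and one would like it to do so on a finite time scale.

We study this question on $\T^3=(\R/2\pi\Z)^3$ for
\begin{align}\label{eq:snls}
 \dd u_t=\bigl(-\gamma u_t+\ii\Delta u_t-\ii|u_t|^2u_t\bigr)\dd t+\sum_{j=1}^mb_j\,\dd W^j_t ,
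\end{align}
where $\gamma>0$, the profiles $b_j\in C^\infty(\T^3;\C)$ are fixed, and $W$ is a standard Brownian motion in $\R^m$. Liu, Lu and Shi \cite{LLS} proved that a cubic saturation condition on the profiles gives a unique invariant measure. Their measure is concentrated on $H^{2-}$ and attracts solutions at every polynomial rate.

Our main result is that the convergence is exponential for every $\gamma>0$ and almost every forcing of rank $m\ge2$. Under a hypothesis weaker than that of \cite{LLS}, and with no genericity, we obtain the rate $\exp(-ct^{1/4})$. The invariant measure is concentrated on $C^\infty$ in both cases. We do not prove exponential mixing for every saturating forcing: trigonometric polynomial profiles, in particular, only receive the stretched exponential rate. Precise statements are in Section~\ref{sec:setting}.

The obstacle to an exponential rate is the effect of rare excursions. The $H^1$ norm reaches a level $K$ with probability at most $Ce^{-cK}$. During a unit of time at that level, the Strichartz estimates allow the distance between two solutions to grow by a factor $\exp(CK^4)$. The couplings of \cite{LL,LLS} compensate the compact part of the difference dynamics on a fixed Lyapunov sublevel. They leave the excursions uncontrolled, and one with $K\sim t^{1/4}$ may undo all the contraction gained up to time $t$. To do better, we compensate at time $t$ in all states of norm up to $t$. This requires control of a power of $t$ many modes, at cost $e^{o(t)}$ and with exponentially small failure probability.

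Three ingredients make this possible. The first is a quantitative form of the stable--compact structure of \cite{LLS}. It also shows that the solution is exponentially close to a smooth function with explicit Sobolev bounds; such asymptotic smoothing goes back to Goubet \cite{Go} and is central in \cite{CXZ}. The second is a lower bound for the Malliavin matrix whose exponent is linear in the bracket length. We use a stochastic Taylor expansion, as in Kusuoka and Stroock \cite{KS}, to observe one direction with small positive probability. A determinant argument, modelled on the elliptical potential lemma of statistical learning \cite{APS}, then treats all directions at once. The third is algebraic. Brackets with the drift produce the Laplacian of the profiles, up to a harmless weight. For typical profiles, finitely many high powers of the Laplacian separate points at very small scales, so that brackets of length $n$ resolve frequencies beyond any power of $n$.

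The closest precedent for the second ingredient is the work of Lin, Liu and Lu \cite{LLL} on the primitive equations. They track the length and coefficient cost of Lie brackets and use the nondegeneracy of Brownian signatures. Their argument relies on parabolic dissipation of high frequencies, and they point out that it does not apply to \eqref{eq:snls}. Our regularized control is that of Hairer and Mattingly \cite{HM06}, realized as a finite shift of the noise as in \cite{KNS,LLS}.

We close with related results for Schr\"odinger equations. Debussche and Odasso \cite{DO} proved polynomial mixing on an interval when enough modes are forced. Nersesyan and Pan \cite{NP} did so on the line, and record exponential mixing for the weakly damped white-forced equation as open, even on the torus. Large damping is treated in \cite{BFZ,NS}. Chen, Xiang and Zhang \cite{CXZ} proved exponential mixing on the circle for bounded degenerate noise, where large excursions do not occur.

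\section{Settings and main results}\label{sec:setting}

We regard $H^s=H^s(\T^3;\C)$ as a real Hilbert space with norm $\norm\cdot_s$. The $L^2$ norm and real inner product are $\norm\cdot$ and $(\cdot,\cdot)$. Put
\begin{align*}
 \sN(u)=|u|^2u,\qquad B\xi=\sum_j\xi_jb_j,\qquad
 \cE(u)=\tfrac12\norm{\nabla u}^2+\tfrac14\norm u_{L^4}^4 .
\end{align*}
Unless stated otherwise, constants may depend on $\gamma$ and on the profiles.

We use the following facts from \cite[Appendix A]{LLS}; none of them needs saturation. For each $x\in H^1$ and almost every Wiener path $\omega$, equation \eqref{eq:snls} has a unique global solution $\Phi_t(x,\omega)$, continuous in $H^1$ and locally in $L^{7/2}_tL^\infty_x$. The map $\Phi$ is Borel and defines a Markov semigroup $P_t$. The energy satisfies
\begin{align}\label{eq:ito}
 \dd\cE(u_t)=\bigl(-2\gamma\cE(u_t)+\mathsf G(u_t)\bigr)\dd t+\dd\mathsf M_t,\qquad
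 \dd\langle\mathsf M\rangle_t\le C(1+\cE(u_t))^{3/2}\dd t,
\end{align}
where $\mathsf M$ is a martingale and
\begin{align*}
 \mathsf G(u)=\frac12\sum_j\Bigl(\norm{\nabla b_j}^2+\int_{\T^3}|u|^2|b_j|^2+2(\Rea u\bar b_j)^2\Bigr)-\frac\gamma2\norm u_{L^4}^4\le C .
\end{align*}
For every $r\ge1$,
\begin{align}\label{eq:lyap}
 P_t(1+\cE)^r\le e^{-c_rt}(1+\cE)^r+C_r .
\end{align}
Finally, invariant probability measures exist, and each integrates all powers of $\cE$.

\subsection{Bracket saturation}
Consider the polynomial vector fields on $C^\infty(\T^3;\C)$
\begin{align*}
 X_0(u)=-\gamma u+\ii\Delta u-\ii\sN(u),\qquad X_j(u)=b_j\quad(1\le j\le m),
\end{align*}
with the bracket $[X,Y]=\ad_XY=DY[X]-DX[Y]$. An \emph{$n$-bracket} is an iterated bracket with at most $n$ entries from $X_0,\dots,X_m$, not all equal to $X_0$; a single $X_j$, $j\ge1$, is allowed. Let $\cK_n$ be the set of real linear combinations of $n$-brackets whose \emph{coefficient sum}, meaning the sum of the absolute values of the coefficients, is at most $e^n$. Let $\cC_n$ be the set of constant fields in $\cK_n$. We identify it with a compact set of smooth functions and put
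\begin{align*}
 \fa(n)=\sup_{\norm F_1\le1}\ \min_{\phi\in\cC_n}\norm{F-\phi}.
\end{align*}

\begin{definition}
The forcing is \emph{bracket saturating} if $\fa(n)\to0$. It is \emph{rapidly saturating} if $\fa(n)=O(n^{-k})$ for every $k$ and, for some $C$, $\max_j\norm{b_j}_s\le e^{Cs^2}$ for all $s\ge1$.
\end{definition}

\begin{remark}\label{rem:cubic}
Cubic saturation in \cite{LLS} means that the space generated from $\operatorname{Ran}B$ by the maps $\phi\mapsto\ii D^3\sN[\phi,h,k]$, $h,k\in\operatorname{Ran}B$, is dense in $H^1$. Since $\ii D^3\sN[\phi,h,k]=-[\phi,[h,[k,X_0]]]$, that space lies in the linear space $\bigcup_n\cC_n$. The unit ball of $H^1$ is compact in $L^2$, so cubic saturation implies bracket saturation.
\end{remark}

\subsection{Main theorem}
Write $\mathcal W_{p,H^s}$ for the $p$-Wasserstein distance of $H^s$.

\begin{theorem}\label{thm:main}
Let $\gamma>0$ and let the forcing be smooth and bracket saturating. Put $\vartheta=1$ if it is rapidly saturating, and $\vartheta=1/4$ otherwise. Then $P_t$ has a unique invariant probability measure $\mu$, and $\int\norm u_s^p\,\dd\mu<\infty$ for all $s$ and all $p\ge1$. For each $1\le p<\infty$ there are $c,C,L>0$ such that
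\begin{align}\label{eq:main}
 \mathcal W_{p,H^1}\bigl(P_t(x,\cdot),\mu\bigr)\le C(1+\cE(x))^L\exp(-ct^{\vartheta}),\qquad x\in H^1,\ t\ge0 .
\end{align}
If $1<s<k$ and $x\in H^k$, the same estimate holds for $\mathcal W_{p,H^s}$, with $\norm x_k$ in place of $\cE(x)$ and constants depending also on $s,k$.
\end{theorem}

Under cubic saturation $\mu$ also has full support, by \cite{LLS}. The next theorem shows that the case $\vartheta=1$ is typical. Let $\mathfrak m$ be the law on $C^\infty(\T^3;\C^m)$ of
\begin{align}\label{eq:gauss}
 b_l(x)=\sum_{k\in\Z^3}\sigma_k\xi_{l,k}e^{\ii k\cdot x},\qquad
 \sigma_0=1,\quad\sigma_k=e^{-(\log|k|)^2}\quad(k\ne0),
\end{align}
where the $\xi_{l,k}$ are independent standard complex Gaussian variables.

\begin{theorem}\label{thm:typical}
For $\mathfrak m$-almost every $b$ whose components have no common zero, the forcing is rapidly saturating for every $\gamma>0$. Consequently \eqref{eq:main} holds with $\vartheta=1$, for every $\gamma>0$, for almost every $b$ when $m\ge2$, and on a set of positive measure when $m=1$.
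\end{theorem}

\begin{remark}
The measure $\mathfrak m$ has full support, so for $m\ge2$ the exponentially mixing forcings are dense in $C^\infty$. It is quasi-invariant under translation by trigonometric polynomials, and rapid saturation is unchanged when $b$ is multiplied by a positive constant. Thus, if $m\ge2$, $b^0$ is a trigonometric polynomial and $\delta>0$, the forcing $b^0+\delta b$ mixes exponentially for almost every $b$.

For $b^0$ itself, evaluating brackets at $u=0$ shows that $\cC_n$ only contains frequencies up to $Cn$. Hence $\fa(n)\ge c/n$, and we can only prove $\vartheta=1/4$ when $b^0$ is saturating. We do not claim that this exponent is optimal.
\end{remark}

\section{A mixing criterion}\label{sec:criterion}

This section turns a local coupling with small losses into a global rate. The argument is a renewal version of the Harris theorem in the form of \cite{HM11}.

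Let $P$ be a Markov kernel on a measurable space $X$, and let $\varrho\le1$ be a measurable metric. Let $\cV\ge1$ be measurable, with $P^n\cV^r\le e^{-cn}\cV^r+C$ for $r=1,2$.

\begin{definition}
A \emph{killed coupling} from $(x,y)$ is an adapted process $(u_n,v_n,Z_n)$ starting from $(x,y,1)$, with $Z_n\ge0$ nonincreasing, such that
\begin{align*}
 \E[Z_{n+1}g(u_{n+1})\mid\cF_n]\le Z_nPg(u_n),\qquad
 \E[Z_{n+1}g(v_{n+1})\mid\cF_n]\le Z_nPg(v_n)
\end{align*}
for all measurable $g\ge0$. Its \emph{losses} are $p_n=\E(Z_n-Z_{n+1})$.
\end{definition}

\begin{assumption}\label{ass}
There are $\vartheta\in(0,1]$ and $c_0>0$ with the following property. For each $\delta>0$ there are a measurable set $\cO\subset\{\cV\le2\}$ and a constant $C_\delta$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for every $R$ and all sufficiently large $T$, $\inf_{\cV(x)\le R}P^T(x,\cO)>0$;
\item from every pair in $\cO^2$ there is a killed coupling with
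\begin{align*}
 \E[Z_n\varrho(u_n,v_n)]\le C_\delta e^{-c_0n^\vartheta},\qquad
 \sum_{n\ge0}p_n^{1/2}e^{c_0(n+1)^\vartheta}\le\delta .
\end{align*}
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:criterion}
Under Assumption~\ref{ass} there are $c,C>0$ such that every measurable $1$-Lipschitz function $f:X\to[0,1]$ satisfies
\begin{align*}
 |P^nf(x)-P^nf(y)|\le C(\cV(x)+\cV(y))e^{-cn^\vartheta}.
\end{align*}
\end{theorem}

\begin{proof}
For $\beta\in(0,1]$ and $c\in(0,c_0]$, to be chosen, set $w(n)=e^{cn^\vartheta}$ and
\begin{align*}
 [g]=\sup_{x,y}\frac{|g(x)-g(y)|}{2+\beta\cV(x)+\beta\cV(y)},\qquad
 \Delta_n=\max_{k\le n}w(k)[P^kf].
\end{align*}
Note that $w(n+k)\le w(n)w(k)$.

\emph{Step 1: pairs in $\cO$.}
Let $x,y\in\cO$. The formula
\begin{align*}
 \nu_k(g)=\E[Z_kPg(u_k)]-\E[Z_{k+1}g(u_{k+1})]
\end{align*}
defines a positive measure of mass $p_k$, dominated by $P^{k+1}(x,\cdot)$. By Cauchy--Schwarz, $\nu_k(\cV)\le Cp_k^{1/2}$. Define $\tilde\nu_k$ in the same way from $v$. The two measures have equal mass, so $|\nu_k(g)-\tilde\nu_k(g)|\le C_1p_k^{1/2}[g]$, with $C_1$ independent of $\beta$ and $\delta$. Telescoping gives
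\begin{align*}
 P^nf(x)=\E[Z_nf(u_n)]+\sum_{k<n}\nu_k(P^{n-k-1}f),
\end{align*}
and likewise for $y$. Fix $\delta=1/C_1$. Subtracting the two identities yields
\begin{align}\label{eq:local}
 w(n)|P^nf(x)-P^nf(y)|\le C_\delta+\Delta_n .
\end{align}

\emph{Step 2: arbitrary pairs.}
Choose $T$, $C_2\ge1$ and $p\in(0,1)$ so that $P^T\cV\le\cV/4+C_2$, and $P^T(x,\cO)\ge\sqrt p$ whenever $\cV(x)\le8C_2$. Put $\beta=p/(4C_2)$ and $S=\cV(x)+\cV(y)$. Couple $T$ steps independently. Use \eqref{eq:local} on $\cO^2$ and the definition of $\Delta_n$ elsewhere. This gives
\begin{align*}
 w(n)|P^{n+T}f(x)-P^{n+T}f(y)|
 \le C_\delta+\Delta_n\bigl(2+\tfrac14\beta S+2\beta C_2-P^T(x,\cO)P^T(y,\cO)\bigr).
\end{align*}
The last bracket is at most $2+\beta S/2$ if $S\ge8C_2$, and at most $2-p/2+\beta S/4$ otherwise. In both cases it is at most $\theta(2+\beta S)$, with $\theta<1$ independent of $c$. Choose $c$ so small that $\theta'=\theta w(T)<1$. Then $w(n+T)[P^{n+T}f]\le C+\theta'\Delta_n$. Since $\Delta_T\le w(T)$, induction shows that $\Delta_n$ is bounded, uniformly in $f$.
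\end{proof}

\section{Mixing for the cubic stochastic NLS}

We verify Assumption~\ref{ass} for \eqref{eq:snls} and then prove the two main theorems.

Fix $\alpha=1/20$ and a smooth radial function $0\le\chi\le1$ that equals one on the unit ball and vanishes outside the ball of radius two. Let $\Pi_{\le\Lambda}$ be the Fourier multiplier $\chi(k/\Lambda)$, and let $\Pi_{>\Lambda}=1-\Pi_{\le\Lambda}$.

For $K\ge2$, a solution $u$ with driver $\omega$ is called \emph{$K$-tame} on an interval $I$ if
\begin{align*}
 \sup_{t\in I}\norm{u_t}_1\le K,\qquad|\omega_t-\omega_r|\le K|t-r|^{1/3}\quad(r,t\in I,\ |t-r|\le1).
\end{align*}
If also $|I|\le1$, Lemma~\ref{lem:local} gives $\int_I\norm{u_t}_{L^\infty}^2\dd t\le CK^4$ and
\begin{align}\label{eq:tame}
 \sup_I\norm{u_t}_1\le CK,\qquad\norm u_{L^{7/2}(I;C^\alpha)}\le CK^3,\qquad\norm{u_t-u_r}\le CK^2|t-r|^{1/6}.
\end{align}
We write $K_n$ for the least $K\ge2$ such that $u$ is $K$-tame on $[n,n+1]$. On a union of consecutive unit blocks, $u$ is tame with constant $2\max K_n$.

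\subsection{The quantitative stable--compact structure}
As in \cite{LLS}, we have $\sN(v)-\sN(u)=\sd\,(v-u)+\scc\,\overline{(v-u)}$, where
\begin{align*}
 \sd=2\int_0^1|(1-\theta)u+\theta v|^2\dd\theta,\qquad\scc=\int_0^1((1-\theta)u+\theta v)^2\dd\theta .
\end{align*}
Let $U^{u,v}(t,r)$ be the propagator of
\begin{align*}
 \partial_t\xi=\mathcal L\xi:=(-\gamma+\ii\Delta)\xi-\ii\sd\xi-\ii\scc\bar\xi .
\end{align*}
It transports the difference of two solutions with the same driver, and
\begin{align}\label{eq:crude}
 \norm{U^{u,v}(t,r)}_{L^2\to L^2}\le\exp\Bigl(C\int_r^t\norm{u}_{L^\infty}^2+\norm{v}_{L^\infty}^2\Bigr).
\end{align}
The next lemma shows that data which are small in $H^{-1}$ decay almost at the free rate.

\begin{lemma}\label{lem:sc}
There is an absolute constant $\kappa>0$ with the following property. Let $u,v$ satisfy \eqref{eq:tame} on $I=[t_0,t_1]$, with $|I|\le1$. If $\norm\xi\le r$ and $\norm\xi_{-1}\le\varepsilon r$, where $0<\varepsilon\le1$, then
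\begin{align*}
 \norm{U^{u,v}(t_1,t_0)\xi}\le e^{-\gamma|I|}\bigl(1+CK^8\exp(CK^6|I|^{3/7})\,\varepsilon^\kappa\bigr)r .
\end{align*}
\end{lemma}

\begin{proof}
Take $r=1$ and put $\zeta(t)=e^{\gamma(t-t_0)}U^{u,v}(t,t_0)\xi$. By H\"older's inequality, on every subinterval $J\subset I$,
\begin{align*}
 \int_J\norm\sd_{C^\alpha}+\norm\scc_{C^\alpha}\le CK^6|J|^{3/7}.
\end{align*}
Functions in $C^\alpha$ multiply $H^{-\sigma}$ for $\sigma=\alpha/2$. With $\Gamma=\exp(CK^6|I|^{3/7})$, Gronwall's inequality and interpolation give $\norm{\zeta(t)}\le\Gamma$ and $\norm{\zeta(t)}_{-\sigma}\le\Gamma\varepsilon^\sigma$. Since $\sd$ is real,
\begin{align*}
 \norm{\zeta(t_1)}^2=\norm\xi^2+2\Ima\int_I\!\int_{\T^3}\scc\,\bar\zeta^{\,2}.
\end{align*}

Let $\lambda\ge1$ and $h\le1$. Split $I$ into at most $2/h$ intervals $J$ of length at most $h$, with left endpoints $t_J$. Put $\scc_J=\Pi_{\le\lambda}\scc(t_J)$ and $\zeta_J(t)=e^{\ii(t-t_J)\Delta}\zeta(t_J)$. Then $\norm{\Pi_{>\lambda}\scc}_{L^1(I;L^\infty)}\le CK^6\lambda^{-\alpha}$. For $t\in J$, \eqref{eq:tame} and Duhamel's formula give
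\begin{align*}
 \norm{\Pi_{\le\lambda}\scc(t)-\scc_J}_{L^\infty}\le C\lambda^3K^3h^{1/6},\qquad
 \sum_k|\hat\scc_J(k)|\le C\lambda^3K^2,\qquad
 \norm{\zeta-\zeta_J}\le CK^6h^{3/7}\Gamma .
\end{align*}
The conjugate interaction has no resonance at high frequency, because
\begin{align*}
 \Bigl|\int_Je^{\ii(t-t_J)(|k|^2+|l|^2)}\dd t\Bigr|\le C\langle k\rangle^{-2}.
\end{align*}
Young's convolution inequality therefore gives
\begin{align*}
 \Bigl|\int_J\!\int_{\T^3}\scc_J\bar\zeta_J^{\,2}\Bigr|\le C\lambda^3K^2\norm{\zeta(t_J)}_{-2}\norm{\zeta(t_J)}\le C\lambda^3K^2\Gamma^2\varepsilon^\sigma .
\end{align*}
Summing over $J$, we obtain
\begin{align*}
 \norm{\zeta(t_1)}^2\le1+CK^8\Gamma^2\bigl(\lambda^{-\alpha}+\lambda^3h^{1/6}+\lambda^3h^{-1}\varepsilon^\sigma\bigr).
\end{align*}
Take $\lambda=\varepsilon^{-\sigma/28}$ and $h=\lambda^{-24}$. The claim follows with $\kappa=\alpha\sigma/28$.
\end{proof}

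\subsection{Asymptotic regularity gain}
We now apply Lemma~\ref{lem:sc} to the high frequency part of a single solution. The dependence on $s$ below will matter. Put $\beta_s=1+\max_j\norm{b_j}_{s+2}$.

\begin{lemma}\label{lem:tail}
Let $u$ be $K$-tame on $[t_0,t]$ and let $s\ge1$. Suppose that $\norm{\Pi_{>\Lambda}u_{t_0}}\le a_0+a_1\Lambda^{-s}$ for all $\Lambda\ge1$. Then, with $C$ independent of $s$,
\begin{align*}
 \norm{\Pi_{>\Lambda}u_t}\le Ca_0e^{-\gamma(t-t_0)/4}+\bigl(Ca_1+e^{Cs^2}K^{Cs}\beta_s\bigr)\Lambda^{-s},\qquad\Lambda\ge1 .
\end{align*}
\end{lemma}

\begin{proof}
\emph{Step 1: one short interval.}
Put $w=\Pi_{>\Lambda}u$, $y_\Lambda=\norm w$, $u_{\rm lo}=\Pi_{\le\Lambda/8}u$ and $u_{\rm hi}=u-u_{\rm lo}$. Then $\Pi_{>\Lambda}\sN(u_{\rm lo})=0$ and $\Pi_{>\Lambda}u_{\rm hi}=w$. The pair $(u_{\rm lo},u)$ satisfies \eqref{eq:tame}. With its coefficients $\sd,\scc$,
\begin{align*}
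 \dd w=(\mathcal Lw+F)\dd t+\Pi_{>\Lambda}B\,\dd W,\qquad
 F=-\ii[\Pi_{>\Lambda},\sd]u_{\rm hi}-\ii[\Pi_{>\Lambda},\scc]\bar u_{\rm hi}.
\end{align*}
The convolution kernel of $\Pi_{\le\Lambda}$ gives $\norm F\le C\Lambda^{-\alpha}\norm u_{C^\alpha}^2\,y_{\Lambda/8}$.

Let $J=[r,r+h]$ with $h\le K^{-14}$, so that $K^6h^{3/7}\le1$. Subtracting $\Pi_{>\Lambda}B(W-W_r)$ from $w$ replaces the noise by a source whose $L^1(J;L^2)$ norm is at most $CK\beta_s\Lambda^{-s}$. Since $\norm w_{-1}\le\Lambda^{-1}\norm w$, Lemma~\ref{lem:sc} and \eqref{eq:crude} give
\begin{align*}
 y_\Lambda(r+h)\le e^{-\gamma h}(1+CK^8\Lambda^{-\kappa})y_\Lambda(r)+C\Lambda^{-\alpha}\sup_Jy_{\Lambda/8}+CK\beta_s\Lambda^{-s}.
\end{align*}

\emph{Step 2: iteration in time and in frequency.}
Let $\Lambda_0=C_*^sK^{C_*}$ with $C_*$ large, and let $\Lambda\ge\Lambda_0$. Then $CK^8\Lambda^{-\kappa}\le\gamma K^{-14}/2$. Iterate Step~1 with steps of length $K^{-14}$ and one last shorter step. For $Y_\Lambda=\sup_{t_0\le r\le t}e^{-\gamma(t-r)/4}y_\Lambda(r)$ this gives
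\begin{align*}
 Y_\Lambda\le Ce^{-\gamma(t-t_0)/4}y_\Lambda(t_0)+CK^{14}\Lambda^{-\alpha}Y_{\Lambda/8}+CK^{15}\beta_s\Lambda^{-s}.
\end{align*}
By the choice of $\Lambda_0$, the coefficient of $Y_{\Lambda/8}$ is at most $8^{-s}/2$. For $\Lambda\le\Lambda_0$ we have $Y_\Lambda\le K\Lambda_0^s\Lambda^{-s}$. Induction along $\Lambda\mapsto8\Lambda$ now yields
\begin{align*}
 Y_\Lambda\le2Ca_0e^{-\gamma(t-t_0)/4}+2\bigl(Ca_1+CK^{15}\beta_s+K\Lambda_0^s\bigr)\Lambda^{-s}.\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor:smooth}
Every invariant probability measure has all moments in every $H^s$. If $1\le s<k$, $p\ge1$ and $x\in H^k$, then $\sup_t\E\norm{u_t}_s^p\le C(1+\norm x_k)^L$ for some $C,L$ depending on $s,k,p$.
\end{corollary}

\begin{proof}
Fix $k\ge1$ and $\Lambda$, and put $T=4\gamma^{-1}k\log\Lambda$. If $t\ge T$, apply Lemma~\ref{lem:tail} with exponent $k$ on $[t-T,t]$, taking $a_0=K$ and $a_1=0$. If $t<T$, apply it on $[0,t]$ with $a_0=0$ and $a_1=\norm x_k$. In both cases $K$ is twice the maximum of at most $T+2$ block variables $K_n$. Lemma~\ref{lem:blocks}(i) gives
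\begin{align*}
 \E\norm{\Pi_{>\Lambda}u_t}^p\le C(1+\log\Lambda)(1+\norm x_k)^L\Lambda^{-kp}.
\end{align*}
Dyadic summation proves the second assertion. When $t\ge T$, the same bound holds with $\norm x_1$ in place of $\norm x_k$. Integrating it against an invariant measure proves the first assertion.
\end{proof}

\subsection{A quantitative bound for the Malliavin matrix}\label{subsec:mall}
In this subsection constants depend only on $\gamma$ and $m$. Fix an integer $d\ge1$, put $s=100d$, and suppose that
\begin{align}\label{eq:param}
 M\ge\max(M_0,e^s),\qquad\norm{\bar x}_s\le M,\qquad\norm{b_j}_{s+2}\le M,\qquad\varepsilon\ge\max(\fa(d),1/M).
\end{align}
Set $\ell=M^{-A}$. The constant $A$, and then $M_0$, are chosen sufficiently large.

Let $\bar u$ be the solution from $\bar x$, let $J_t$ be its linearized flow, and put $Q_t=J_t^{-1}$. The algebra constant of $H^r$, $2\le r\le s$, is at most $C2^s\le CM$. Apply Picard iteration to $\bar u-B\omega$. For $t\le\ell$, and as long as $|\omega|\le1$, it gives $\norm{\bar u_t}_s\le CM$ and
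\begin{align}\label{eq:smoothflow}
\begin{gathered}
 \norm{J_t^{\pm1}}_{H^r\to H^r}\le1+M^{-2}\quad(r=-1,0,1,s),\\
 \norm{\partial_tQ_tb_j}\le M^C,\qquad
 \norm{Q_t(\omega)-Q_t(\omega')}_{L^2\to L^2}\le\norm{\omega-\omega'}_\infty .
\end{gathered}
\end{align}

The following estimate is uniform in the direction $\psi$, and its exponent is linear in $d$.

\begin{proposition}\label{prop:mall}
There is an event $\Omega_*$, defined by a condition that is Borel in $(\bar x,\omega)$, with $\PP(\Omega_*^c)\le e^{-M}$. On $\Omega_*$ one has $\sup_{[0,\ell]}|W|\le1/2$ and
\begin{align*}
 \sum_j\int_0^\ell(\psi,Q_tb_j)^2\dd t\ge\eta\norm\psi^2
 \quad\text{for all $\psi\in L^2$ with }\norm\psi_{-1}>8\varepsilon\norm\psi,
\end{align*}
where $\eta=\ell^{14d}$.
\end{proposition}

\begin{proof}
The proof has three steps. Put $\tau=\ell^2$, $t_i=i\tau$, $I=\lfloor1/\ell\rfloor$ and $k=12d$. Let $\sigma$ be the exit time of $W$ from the unit ball.

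\emph{Step 1: It\^o words.}
Put $\cD_l=\ad_{X_l}$ for $l\ge1$, and $\cD_0=\ad_{X_0}+\frac12\sum_{l\ge1}\cD_l^2$. For a word $w=(w_1,\dots,w_n)$ in the letters $0,\dots,m$, set $Y_{j,w}=\cD_{w_n}\cdots\cD_{w_1}b_j$.

If $|w|\le k$, then $Y_{j,w}(u)$ is a sum of at most $(Ck)^{2k}$ monomials, with coefficients at most $C^k$. Each monomial has at most $2k+1$ factors among $u$, the $b_l$ and their conjugates, and contains at most $k$ Laplacians. Hence $Y_{j,w}$ is a polynomial map $H^{s-2}\to H^2$, and $\norm{Y_{j,w}(\bar u_t)}\le M^{Ck}$ for $t\le\sigma\wedge\ell$. With $\dd W^0=\dd t$, It\^o's formula gives
\begin{align}\label{eq:itoword}
 \dd\bigl(Q_tY_{j,w}(\bar u_t)\bigr)=\sum_{l=0}^mQ_tY_{j,wl}(\bar u_t)\,\dd W^l_t .
\end{align}

Every $d$-bracket has the form $\pm\ad_{Z_1}\cdots\ad_{Z_r}X_j$ with $j\ge1$, where the $Z_i$ are iterated brackets of the generators. Expand these using $\ad_{[Z,Z']}=[\ad_Z,\ad_{Z'}]$, and express $\ad_{X_0}$ through the $\cD_l$. It follows that each element of $\cK_d$ is a combination of fields $Y_{j,w}$ with $|w|\le2d$ and coefficient sum at most $e^{Cd}$.

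\emph{Step 2: one direction on one cell.}
Condition on $\cF_{t_i}$, and suppose that $\sup_{[0,t_i]}|W|\le1/2$. Let $\psi$ be an $\cF_{t_i}$-measurable unit vector with $\norm\psi_{-1}>8\varepsilon$. We claim that, with conditional probability at least $1/(8M)$,
\begin{align}\label{eq:success}
 \sigma>t_{i+1}\quad\text{and}\quad\sum_j\int_{t_i}^{t_{i+1}}(\psi,Q_tb_j)^2\dd t\ge2\eta .
\end{align}

By \eqref{eq:smoothflow}, the vector $\psi'=Q_{t_i}^*\psi$ satisfies $\norm{\psi'}\le2$ and $\norm{\psi'}_{-1}>4\varepsilon$. So there is $F$ in the unit ball of $H^1$ with $(\psi',F)>4\varepsilon$. Since $\fa(d)\le\varepsilon$, there is $\phi\in\cC_d$ with $(\psi',\phi)>2\varepsilon$. Put $c_{j,w}=(\psi',Y_{j,w}(\bar u_{t_i}))$. The field $\phi$ is constant, so Step~1 provides $j$ and $w^*$ with
\begin{align*}
 |w^*|\le2d,\qquad|c_{j,w^*}|\ge\varepsilon e^{-Cd}\ge M^{-C}.
\end{align*}

On $\{\sigma>t_{i+1}\}$, iterating \eqref{eq:itoword} gives
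\begin{align*}
 (\psi,Q_{t_i+t}b_j)=\mathsf P(t)+\mathsf R(t),\qquad\mathsf P(t)=\sum_{|w|<k}c_{j,w}I_w(t),\qquad0\le t\le\tau .
\end{align*}
Here $I_w$ is the iterated It\^o integral of the increments after $t_i$. The remainder $\mathsf R$ is a sum of $(m+1)^k$ integrals of order $k$, whose integrands are cut off at $\sigma$ and bounded by $M^{Ck}$. Write $|f|_\tau^2=\tau^{-1}\int_0^\tau f^2$. For $A$ large,
\begin{align}\label{eq:rem}
 \E|\mathsf R|_\tau^2\le\tau^kM^{Ck}\le\tau^{6d}.
\end{align}

Write $w^*=0^{a_0}l_10^{a_1}\cdots l_q0^{a_q}$ with $l_1,\dots,l_q\ge1$. Consider all words with this same sequence of nonzero letters. Their contribution to $\mathsf P(t)$ is a $q$-fold Wiener integral, orthogonal to the other contributions. Its kernel is
\begin{align*}
 p(g_0,\dots,g_q)=\sum_{a'}c_{j,\,0^{a_0'}l_1\cdots l_q0^{a_q'}}\prod_{r=0}^q\frac{g_r^{a'_r}}{a'_r!},
\end{align*}
where $g_0,\dots,g_q$ are the gaps into which the integration times cut $[0,t]$. With $h=\tau/(q+1)$ we obtain
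\begin{align*}
 \E|\mathsf P|_\tau^2\ge\tau^{-1}\int_{[0,h]^{q+1}}p^2 .
\end{align*}
Each coefficient of a polynomial of degree less than $k$ is at most $C^k$ times its $L^2(0,1)$ norm, by expansion in Legendre polynomials. Apply this in each of the $q+1$ variables. Since $q+2\sum_r a_r\le4d$ and $e^d\le M$,
\begin{align*}
 \E|\mathsf P|_\tau^2\ge\tau^{4d}e^{-Cd^2}c_{j,w^*}^2\ge\tau^{4d}M^{-Cd}\ge\tau^{5d}.
\end{align*}

A sum of Wiener chaoses of order at most $k$ has $L^4$ norm at most $3^{k/2}$ times its $L^2$ norm \cite[Theorem~5.10]{Ja}. With Minkowski's inequality this gives $\E|\mathsf P|_\tau^4\le9^k(\E|\mathsf P|_\tau^2)^2$. As $9^k\le M$, the Paley--Zygmund inequality gives
\begin{align*}
 \PP\bigl(|\mathsf P|_\tau^2\ge\tau^{5d}/2\bigr)\ge1/(4M).
\end{align*}
By \eqref{eq:rem}, the event $|\mathsf R|_\tau^2>\tau^{5d}/8$ has probability at most $8\tau^d$. Also $\PP(\sigma\le t_{i+1})\le Ce^{-c/\tau}$. These two bounds add up to less than $1/(8M)$. So, with probability at least $1/(8M)$, we have $\sigma>t_{i+1}$ and the integral in \eqref{eq:success} is at least $\tau^{5d+1}/8\ge2\tau^{7d}=2\eta$. This proves the claim.

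\emph{Step 3: all directions at once.}
Put $\cG_i=\sum_j\int_0^{t_i}Q_tb_j\otimes Q_tb_j\,\dd t$. Let $\mathcal B_i$ be the event that $\sup_{[0,t_i]}|W|\le1/2$ and some unit vector $\psi$ satisfies
\begin{align*}
 \norm\psi_{-1}>8\varepsilon,\qquad(\cG_i\psi,\psi)<\eta .
\end{align*}
These events decrease in $i$. The two conditions on $\psi$ are open. On $\mathcal B_i$ we may therefore choose $\psi$ as the first suitable element of a fixed countable dense subset of the sphere. Let $\chi_i$ be the indicator that $\mathcal B_i$ occurs and that \eqref{eq:success} holds for this $\psi$.

If $\chi_i=1$, then $((\cG_{i+1}-\cG_i)\psi,\psi)\ge((\eta+\cG_i)\psi,\psi)$. The positive operator
\begin{align*}
 (\eta+\cG_i)^{-1/2}(\cG_{i+1}-\cG_i)(\eta+\cG_i)^{-1/2}
\end{align*}
then has norm at least one. Thus the Fredholm determinant at least doubles:
\begin{align*}
 \det(1+\cG_{i+1}/\eta)\ge2\det(1+\cG_i/\eta).
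\end{align*}
When $\chi_i=0$ it does not decrease.

On the other hand, smoothness bounds the final determinant. On $\mathcal B_I$ we have $\norm{\cG_I}\le1$ and $\norm{Q_tb_j}_s\le2M$. Take $\Lambda=\ell^{-1/10}$. The compression of $\cG_I$ to the frequencies above $\Lambda$ has trace at most $CM^2\Lambda^{-2s}=CM^2\ell^{20d}\le\eta$. By the min--max principle, all but the first $C\Lambda^3$ eigenvalues of $\cG_I$ have sum at most $\eta$. Since $d\le\log(1/\ell)$,
\begin{align*}
 \log\det(1+\cG_I/\eta)\le C\Lambda^3\log(1+1/\eta)+1\le\tfrac12\ell^{-1/2}.
\end{align*}
Hence $\sum_{i<I}\chi_i\le\ell^{-1/2}$ on $\mathcal B_I$.

By Step~2, $\E[e^{-\chi_i}\mid\cF_{t_i}]\le1-1/(16M)$ on $\mathcal B_i$. Therefore
\begin{align*}
 \PP(\mathcal B_I)\le e^{\ell^{-1/2}}\,\E\prod_{i<I}\one_{\mathcal B_i}e^{-\chi_i}\le\exp\Bigl(\ell^{-1/2}-\frac I{16M}\Bigr)\le\tfrac12e^{-M}.
\end{align*}
Take $\Omega_*=\{\sup_{[0,\ell]}|W|\le1/2\}\setminus\mathcal B_I$.
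\end{proof}

\subsection{Compensation and the killed coupling}
The next proposition shifts the noise during a very short time. The shift makes the difference of two solutions small in $H^{-1}$ and hardly increases its $L^2$ norm.

\begin{proposition}\label{prop:comp}
Let $n$ be sufficiently large, $M=\exp(n^{1/4})$, $\ell=M^{-A}$ and $d\le n^{1/10}$. Assume \eqref{eq:param} and
\begin{align*}
 \norm x_1,\norm y_1\le n,\qquad\norm{x-\bar x},\norm{x-y}\le e^{-\gamma n/8}.
\end{align*}
Then there are a shift $h(\omega)\in C_0([0,\ell];\R^m)$ and a weight $\mathsf z(\omega)\in[0,1]$, jointly Borel in $(x,y,\bar x,\omega)$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\E[\mathsf z(W)F(W+h(W))]\le\E F(W)$ for all Borel $F\ge0$;
\item $\E(1-\mathsf z)\le e^{-\gamma n/16}$;
\item if $\mathsf z(\omega)>0$, then $\mathsf e'=\Phi_\ell(y,\omega+h(\omega))-\Phi_\ell(x,\omega)$ satisfies
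\begin{align*}
 \norm{\mathsf e'}\le(1+M^{-1})\norm{x-y},\qquad\norm{\mathsf e'}_{-1}\le20\varepsilon\norm{x-y}.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathsf e=y-x$ and $\delta=e^{-\gamma n/10}$. We use repeatedly that $M^{Cd}=e^{o(n)}$. Outside $\Omega_*$ set $h=0$ and $\mathsf z=0$.

\emph{Step 1: the control.}
For $g\in L^2(0,\ell;\R^m)$ let $\mathcal Ag=\int_0^\ell Q_tB(\Pi g)(t)\,\dd t$. Here $\Pi$ is the orthogonal projection onto step functions with $N$ equal steps. By \eqref{eq:smoothflow}, omitting $\Pi$ changes this operator by at most $M^C/N$. We can thus choose $N\le M^{Cd}$ so that, on $\Omega_*$,
\begin{align}\label{eq:obs}
 \norm{\mathcal A^*\psi}^2\ge\tfrac14\eta\norm\psi^2\qquad\text{whenever }\norm\psi_{-1}>8\varepsilon\norm\psi .
\end{align}
With $\lambda=\eta\varepsilon^2\ge M^{-Cd}$, define
\begin{align*}
 \tilde{\mathsf e}=\lambda(\lambda+\mathcal A\mathcal A^*)^{-1}\mathsf e,\qquad g=-\lambda^{-1}\mathcal A^*\tilde{\mathsf e},\qquad h(t)=\int_0^tg .
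\end{align*}
Then $g$ is a step function and $\mathsf e+\mathcal Ag=\tilde{\mathsf e}$. Moreover $\norm{\tilde{\mathsf e}}\le\norm{\mathsf e}$ and $\norm{\mathcal A^*\tilde{\mathsf e}}^2\le\lambda\norm{\mathsf e}^2$. Either $\norm{\tilde{\mathsf e}}_{-1}\le8\varepsilon\norm{\tilde{\mathsf e}}$, or \eqref{eq:obs} gives $\norm{\tilde{\mathsf e}}\le2\varepsilon\norm{\mathsf e}$. In both cases $\norm{\tilde{\mathsf e}}_{-1}\le8\varepsilon\norm{\mathsf e}$. The resolvent identity and \eqref{eq:smoothflow} give, for $\omega,\omega'\in\Omega_*$,
\begin{align}\label{eq:gbound}
 \norm{g(\omega)}\le M^{Cd}\norm{\mathsf e}\le\delta,\qquad\norm{g(\omega)-g(\omega')}\le\delta\norm{\omega-\omega'}_\infty .
\end{align}

\emph{Step 2: the change of variables.}
Decompose $\omega$ into its normalized increments $\xi\in\R^{mN}$ over the $N$ steps and the independent bridges. Fix the bridges. Then $\norm{\omega-\omega'}_\infty\le|\xi-\xi'|$, and the shift acts as $\Theta(\xi)=\xi+g(\xi)$.

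By \eqref{eq:gbound}, $\Theta$ is injective on the section of $\Omega_*$, and its inverse has Lipschitz constant at most $(1-\delta)^{-1}$. It therefore pushes Lebesgue measure on the section to a measure bounded by $(1-\delta)^{-mN}$ times Lebesgue measure. The standard Gaussian density $\varphi$ satisfies $\varphi(\xi)e^{-\delta|\xi|-\delta^2/2}\le\varphi(\Theta\xi)$. Hence (i) holds with
\begin{align*}
 \mathsf z=\one_{\Omega_*}(1-\delta)^{mN}e^{-\delta|\xi|-\delta^2/2}.
\end{align*}
Also $\E(1-\mathsf z)\le e^{-M}+CN\delta$, which gives (ii).

\emph{Step 3: the exact difference.}
Let $u=\Phi(x,\omega)$ and $v=\Phi(y,\omega+h)$, with $\omega\in\Omega_*$. By Lemma~\ref{lem:local}(i) and the bound on $\bar u$, the three solutions $u,v,\bar u$ exist on $[0,\ell]$. Their norms are at most one in $L^2_tL^\infty_x$ and at most $CM$ in $L^{7/2}_tC^\alpha_x$. By \eqref{eq:crude} and \eqref{eq:gbound}, they stay within $C\delta$ of each other in $L^2$.

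The interpolation inequality $\norm f_{L^\infty}\le C\norm f^\theta\norm f_{C^\alpha}^{1-\theta}$, with $\theta=\alpha/(\alpha+3/2)$, shows that they are within $CM\delta^\theta$ in $L^2_tL^\infty_x$. Since $U^{\bar u,\bar u}(\ell,t)=J_\ell Q_t$, Duhamel's formula gives
\begin{align*}
 \sup_{t\le\ell}\norm{U^{u,v}(\ell,t)-J_\ell Q_t}_{L^2\to L^2}\le CM\delta^\theta .
\end{align*}
Now $\mathsf e'=U^{u,v}(\ell,0)\mathsf e+\int_0^\ell U^{u,v}(\ell,t)Bg(t)\,\dd t$. Consequently
\begin{align*}
 \norm{\mathsf e'-J_\ell\tilde{\mathsf e}}\le CM^{Cd}\delta^\theta\norm{\mathsf e}\le M^{-2}\norm{\mathsf e}.
\end{align*}
Step~1, \eqref{eq:smoothflow} and $\varepsilon\ge1/M$ give (iii).
\end{proof}

We now alternate compensation with the decay of Lemma~\ref{lem:sc}. The two values of $\vartheta$ differ only in how often, and how accurately, we compensate.

\begin{proposition}\label{prop:coupling}
Under the hypotheses of Theorem~\ref{thm:main}, Assumption~\ref{ass} holds with the stated $\vartheta$, for $X=H^1$, $P=P_1$, $\cV=1+\cE$ and $\varrho(x,y)=1\wedge\norm{x-y}$.
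\end{proposition}

\begin{proof}
We take $\cO=\{\norm x_1\le r\}$, with $r\le1$ small.

\emph{Step 1: accessibility.}
Without noise, the mass and the energy decay at least like $e^{-2\gamma t}$. So for all large $T$, the noiseless flow sends $\{\cV\le R\}$ into $\{\norm x_1\le r/2\}$, through a bounded subset of $H^1$. Apply the Lipschitz dependence in Lemma~\ref{lem:local}(i) on finitely many intervals. It shows that $u_T\in\cO$ whenever $\sup_{[0,T]}|W|$ is below a threshold depending only on $R,r,T$. This proves Assumption~\ref{ass}(i).

\emph{Step 2: construction.}
Fix a large integer $n_0$, and put $M_n=\exp(n^{1/4})$. For $n\ge n_0$, divide $[n,n+1]$ into equal \emph{windows} and choose parameters as follows.
\begin{itemize}
\item If $\vartheta=1$, use $n^{14}$ windows, $d=\lfloor n^{1/10}\rfloor$ and $\varepsilon=\varepsilon_n=\max(\fa(d),1/M_n)$.
\item If $\vartheta=1/4$, use one window, a fixed $\varepsilon>0$ chosen in Step~3, and a fixed $d$ with $\fa(d)\le\varepsilon$.
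\end{itemize}
In both cases $s=100d$ satisfies $\beta_{s+1}\le\exp(Cn^{1/5})$.

Let $x,y\in\cO$. The solution $u$ starts from $x$ and is driven by $W$. The solution $v$ starts from $y$ and is driven by a path $\tilde W$, defined below. Put $\mathsf e_t=v_t-u_t$. On $[0,n_0]$ let $\tilde W=W$ and $Z=1$. At the start $t\in[n,n+1)$ of a window, call the pair \emph{admissible} if
\begin{align*}
 u,v\text{ are $n$-tame on }[0,t],\qquad\norm{\mathsf e_t}\le e^{-\gamma t/4},\qquad\norm{\mathsf e_{n_0}}\le e^{-\gamma n_0}.
\end{align*}
We write $Z_t$ for the weight just before this test. If the pair is not admissible, the weight becomes zero, and the later values of $v$ play no role.

Suppose that the pair is admissible. Put $\Lambda_*=\exp(\gamma n/(4s+4))$. Lemma~\ref{lem:tail}, with exponent $s+1$, $t_0=0$, $a_0=1$ and $a_1=0$, gives
\begin{align*}
 \norm{\Pi_{>\Lambda}u_t}\le\exp(Cn^{1/5})\Lambda^{-s-1},\qquad1\le\Lambda\le\Lambda_* .
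\end{align*}
By dyadic summation, $\bar x=\Pi_{\le\Lambda_*}u_t$ satisfies $\norm{\bar x}_s\le M_n$ and $\norm{u_t-\bar x}\le e^{-\gamma n/8}$. So Proposition~\ref{prop:comp} applies to $(u_t,v_t,\bar x)$. On $[t,t+\ell]$, shift the increments of $W$ by $h$ to obtain those of $\tilde W$, and multiply the weight by $\mathsf z$. On the rest of the window let $\tilde W$ have the increments of $W$.

Successive conditioning and Proposition~\ref{prop:comp}(i) show that $(u_n,v_n,Z_n)$ is a killed coupling. They also show that, at each window start $t$,
\begin{align}\label{eq:dom}
 \E\bigl[Z_tF(\tilde W|_{[0,t]})\bigr]\le\E F(W|_{[0,t]}),\qquad F\ge0 .
\end{align}
In particular $v$ is almost surely defined while the weight is positive. Let $\tilde K_k$ be its block variables.

\emph{Step 3: the failed tests.}
Let $q_t=\E[Z_t\one_{\{\text{not admissible at }t\}}]$, for $t\in[n,n+1)$. By \eqref{eq:dom} and Lemma~\ref{lem:blocks}(i), failure of tameness contributes at most $Cne^{-cn}$ to $q_t$. At $t=n_0$, \eqref{eq:crude} gives
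\begin{align*}
 \norm{\mathsf e_{n_0}}\le2r\exp\Bigl(C\sum_{k<n_0}(K_k^4+\tilde K_k^4)\Bigr).
\end{align*}
So the distance tests at $n_0$ contribute a term that tends to zero with $r$, uniformly in $x,y\in\cO$. It remains to consider the distance test at $t>n_0$, on the event that $Z_t>0$ and both solutions are $n$-tame on $[0,t]$.

Let $\vartheta=1$, and let $I\subset[k,k+1]$ be an earlier window. The tameness test holds at the right endpoint of $I$, so both solutions are $(k+1)$-tame on $I$. Since $|I|=k^{-14}$, Proposition~\ref{prop:comp}(iii) and Lemma~\ref{lem:sc} bound the growth of $\norm{\mathsf e}$ across $I$ by the factor
\begin{align*}
 (1+M_k^{-1})\,e^{-\gamma(|I|-M_k^{-A})}\,(1+Ck^8\varepsilon_k^\kappa).
\end{align*}
By rapid saturation, $\varepsilon_k$ decays faster than every power of $k$. For $n_0$ large the factor is therefore at most $e^{-\gamma|I|/2}$. Thus $\norm{\mathsf e_t}\le e^{-\gamma t/2}$, and the distance test never fails.

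Let $\vartheta=1/4$. By Proposition~\ref{prop:comp}(iii) and \eqref{eq:crude}, the growth across block $k$ is at most $\exp(C_1\max(K_k,\tilde K_k)^4)$, with $C_1$ independent of $\varepsilon$. Put $C_2=C_1+\gamma$, and take $R$ from Lemma~\ref{lem:blocks}(ii) with $\theta=\gamma/(8C_2)$. By Lemma~\ref{lem:sc}, we can choose $\varepsilon$ so small that, for large $k$, the growth is at most $e^{-\gamma/2}$ whenever $K_k,\tilde K_k\le R$. Then
\begin{align*}
 \log\norm{\mathsf e_n}\le-\frac{\gamma n}2+C_2\sum_{k<n}\bigl(K_k^4\one_{\{K_k>R\}}+\tilde K_k^4\one_{\{\tilde K_k>R\}}\bigr).
\end{align*}
By \eqref{eq:dom} and Lemma~\ref{lem:blocks}(ii), the distance test contributes at most $C\exp(-cn^{1/4})$ to $q_n$.

\emph{Step 4: conclusion.}
Add the bounds of Step~3 and of Proposition~\ref{prop:comp}(ii) over the at most $n^{14}$ windows of a block. We find $p_n=0$ for $n<n_0$, and
\begin{align*}
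 p_n\le Ce^{-c_1n^\vartheta}+\one_{\{n=n_0\}}\,o(1),\qquad n\ge n_0 .
\end{align*}
Here $C$ and $c_1$ do not depend on $n_0$ or $r$, and $o(1)\to0$ as $r\to0$ with $n_0$ fixed. Moreover, for $n\ge n_0$,
\begin{align*}
 \E[Z_n\varrho(u_n,v_n)]\le e^{-\gamma n/4}+q_n\le e^{-\gamma n/4}+p_n .
\end{align*}
Put $c_0=\min(c_1,\gamma)/4$. Given $\delta$, choose first $n_0$ large and then $r$ small. This proves Assumption~\ref{ass}(ii).
\end{proof}

\subsection{Rapid saturation of typical forcing}
We say that a linear operator on smooth functions has \emph{cost} $k$ if it maps $\cC_n$ into $\cC_{n+k}$ for every $n$. We have $[\cK_n,\cK_{n'}]\subset\cK_{n+n'}$ and $[X_0,\cK_n]\subset\cK_{n+1}$. Costs add under composition. A linear combination with coefficient sum at most $e^{k'}$ of operators of cost $k$ has cost $k+k'$.

The first lemma is deterministic. It extracts powers of the Laplacian from the brackets. Put $\rho_l=|b_l|^2$ and $\sg=\sum_l\rho_l^{18}$.

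\begin{lemma}\label{lem:algebra}
Suppose that $\sg>0$ on $\T^3$. Then $\ii\rho_lb_l\in\bigcup_n\cC_n$, and multiplication by $\sg$ has finite cost. For $j\ge1$, multiplication by $\sg^{12j}|\Delta^jb_1|^4$ has cost $Cj^2$.
\end{lemma}

\begin{proof}
\emph{Step 1: multiplication operators.}
For constant fields $\phi,\phi'$, the field $\mathsf T_{\phi,\phi'}=-[\phi,[\phi',X_0]]$ is linear:
\begin{align*}
 \mathsf T_{\phi,\phi'}u=2\ii\bigl(2\Rea(\phi\bar\phi')u+\phi\phi'\bar u\bigr).
\end{align*}
Bracketing a constant field with it applies this operator to the constant. As computed in \cite{LLS}, $\mathsf T_{\phi,\phi}^2=-12|\phi|^4$. Hence, for $\phi\in\cC_n$, multiplication by $|\phi|^4$ has cost $4n+2$. In particular multiplication by $\sg=\sum_l(|b_l|^4)^9$ has finite cost.

Fix $l$ and write $b=b_l$, $\rho=\rho_l$. Both $\ii\rho b=\frac16\mathsf T_{b,b}b$ and $\rho^2b$ belong to $\bigcup_n\cC_n$.

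\emph{Step 2: isolating the cubic term.}
Write $\bar bu=p+\ii q$, and define the linear fields $\sE u=\ii\rho^2p\,b$ and $\sF u=\rho^2q\,b$. Then
\begin{align*}
 \mathsf T_{b,\rho^2b}=6\sE-2\sF,\qquad\mathsf T_{\ii\rho b,\ii\rho b}=2\sE-6\sF,
\end{align*}
so $\sE,\sF\in\bigcup_n\cK_n$. As operators $\sE^2=\sF^2=0$. Therefore $\ad_\sE^3$ and $\ad_\sF^3$ annihilate every linear field, in particular $-\gamma+\ii\Delta$.

At each point, $\sE$ and $\sF$ are traceless real $2\times2$ matrices. So their brackets with a pointwise Hamiltonian field $-\ii\nabla_uH$ are the Hamiltonian fields of the derivatives of $H$ along $\sE$ and $\sF$. As derivations,
\begin{align*}
 \sE p=0,\qquad\sE q=\rho^3p,\qquad\sF p=\rho^3q,\qquad\sF q=0 .
\end{align*}
Where $\rho>0$ we have $|u|^4=\rho^{-2}(p^2+q^2)^2$. Hence $\sE^4|u|^4=24\rho^{10}p^4$ and $\sF^4|u|^4=24\rho^{10}q^4$, and
\begin{align*}
 \Bigl(\bigl(\tfrac14\sE\sF+\tfrac16\sF^2\bigr)\sE^4+\tfrac14\sF\sE\sF^4\Bigr)|u|^4
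 =24\rho^{16}(p^4+2p^2q^2+q^4)=24\rho^{18}|u|^4 .
\end{align*}
Both sides vanish where $\rho=0$. The Hamiltonian of $-\ii\sN$ is $|u|^4/4$. So the same polynomial in $\ad_\sE,\ad_\sF$ maps $X_0$ to $-24\ii\rho^{18}\sN$. Summing over $l$ gives $\ii\sg\sN\in\bigcup_n\cK_n$.

\emph{Step 3: powers of the Laplacian.}
Since $\sg$ is real, every constant field $\phi$ satisfies
\begin{align*}
 [\sg\phi,X_0]+[\phi,\ii\sg\sN]+\gamma\sg\phi=\ii\Delta(\sg\phi).
\end{align*}
Thus $\phi\mapsto\ii\Delta(\sg\phi)$ has finite cost.

The expression $\sg^{-\lambda}\Delta(\sg^\lambda\phi)$ is a quadratic polynomial in $\lambda$. Evaluate it at $\lambda=-a$ by Lagrange interpolation from $\lambda=1,2,3$, with $\phi=\sg^af$. This gives
\begin{align*}
 \sg^{a+3}\Delta f=\sum_{\lambda=1}^3L_\lambda(-a)\,\sg^{3-\lambda}\Delta\bigl(\sg^\lambda\,\sg^af\bigr),\qquad|L_\lambda(-a)|\le C(1+a)^2 .
\end{align*}
By induction, $\sg^{3j}(\ii\Delta)^jb_1\in\cC_{Cj^2}$. Step~1 completes the proof.
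\end{proof}

The second lemma says that finitely many of these functions separate nearby points by an amount much larger than their distance. For $b$ as in \eqref{eq:gauss}, let $v_j^2=\sum_k|k|^{4j}\sigma_k^2$.

\begin{lemma}\label{lem:embed}
Fix $0<\delta<1$ and $D=\lceil40/\delta\rceil$. For $j\ge1$ put $N=e^j$ and
\begin{align*}
 \zeta_i=v_{j+i}^{-1}\Delta^{j+i}b_1\quad(1\le i\le D),\qquad G=(|\zeta_1|^4,\dots,|\zeta_D|^4).
\end{align*}
Almost surely, for all large $j$, we have $|G|\le N^\delta$ on $\T^3$ and
\begin{align*}
 |G(x)-G(y)|\ge2N^{-\delta}\qquad\text{whenever }\operatorname{dist}(x,y)\ge N^{-1/2}.
\end{align*}
\end{lemma}

\begin{proof}
Constants here may depend on $D$. For $k\ne0$,
\begin{align*}
 \sigma_k|k|^{2j}=e^{j^2}\exp\bigl(-(\log|k|-j)^2\bigr),
\end{align*}
so $v_j\asymp e^{j^2}N^{3/2}$. It follows that $\E|\nabla^r\zeta_i(x)|^2\le CN^{2r}$ for $r=0,1,2$. Gaussian moments and the Gagliardo--Nirenberg inequality give, for $p>3$ and $r=0,1$,
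\begin{align*}
 \E\norm{\nabla^r\zeta_i}_{L^\infty}^p\le C_pN^{rp+3}.
\end{align*}
By the Borel--Cantelli lemma, almost surely $|G|\le N^\delta$ and $|\nabla G|\le N^2$ for large $j$.

Fix $x,y$ at distance at least $N^{-1/2}/2$. We claim that the covariance of the complex Gaussian vector $(\zeta(x),\zeta(y))\in\C^{2D}$ is bounded above and below, uniformly for large $j$. The upper bound is clear. On the annulus $N\le|k|\le2N$,
\begin{align*}
 \frac{\sigma_k|k|^{2(j+i)}}{v_{j+i}}=w_k\,c_i\,\Bigl(\frac{|k|}N\Bigr)^{2i},\qquad w_k\asymp N^{-3/2},\quad c_i\asymp1 .
\end{align*}
So the variance of $\sum_i(a_i\zeta_i(x)+a_i'\zeta_i(y))$ is at least
\begin{align*}
 cN^{-3}\sum_{N\le|k|\le2N}\bigl|Q(|k|/N)e^{\ii k\cdot x}+Q'(|k|/N)e^{\ii k\cdot y}\bigr|^2 ,
\end{align*}
where $Q,Q'$ are polynomials of degree at most $2D$, with coefficient norms comparable to $|a|$ and $|a'|$.

The two diagonal sums are Riemann sums, bounded below by $c(|a|^2+|a'|^2)$. For the cross term, choose a coordinate in which $x-y$ is at distance at least $cN^{-1/2}$ from $2\pi\Z$. Sum by parts on each of the $O(N^2)$ lattice lines in that direction. The cross term is then at most $CN^{-3}N^2N^{1/2}|a||a'|$. This proves the claim.

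The density of $(\zeta(x),\zeta(y))$ is thus bounded by a constant times a fixed product Gaussian density. If $\zeta$ is a complex Gaussian of fixed variance, then $|\zeta|^4$ lies in an interval of length $h$ with probability at most $Ch^{1/2}$. Hence
\begin{align*}
 \PP\bigl(|G(x)-G(y)|\le3N^{-\delta}\bigr)\le CN^{-\delta D/2}\le CN^{-20}.
\end{align*}
Take a union bound over the $O(N^{18})$ relevant pairs in a grid of mesh $N^{-3}$. The Borel--Cantelli lemma and the gradient bound finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}]
Almost surely $|\xi_{l,k}|\le C\langle k\rangle$, and then $\norm{b_l}_s\le e^{Cs^2}$ for $s\ge1$. Fix such a $b$, without common zero, for which Lemma~\ref{lem:embed} holds for every rational $\delta$. These conditions do not involve $\gamma$. Fix $\delta$, and let $j$ be large.

\emph{Step 1: removal of the weight.}
The function $\hat\sg=1-(1-\sg/\max\sg)^{j^2}$ satisfies $1-e^{-cj^2}\le\hat\sg\le1$. It equals $\sg$ times a polynomial in $\sg$ of cost $Cj^2$. Put $\tilde G_i=\hat\sg^{12(j+i)}G_i$. By Lemma~\ref{lem:algebra}, and since $v_{j+i}\ge1$, multiplication by $\tilde G_i$ has cost $Cj^3$. With $R=N^\delta$, Lemma~\ref{lem:embed} gives $|\tilde G|\le R$ and
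\begin{align}\label{eq:sep}
 |\tilde G(x)-\tilde G(y)|\ge R^{-1}\qquad\text{whenever }\operatorname{dist}(x,y)\ge N^{-1/2}.
\end{align}

\emph{Step 2: polynomial approximation.}
Let $f$ be real with $\norm f_1\le1$, and put $f_0=\Pi_{\le N^{1/5}}f$. Then $\norm{f-f_0}\le N^{-1/5}$ and $\norm{f_0}_{C^1}\le CN^{3/10}$. For $z\in\R^D$, let $y(z)$ be a Borel choice of a minimizer of $y\mapsto|z-\tilde G(y)|$, and put $H(z)=f_0(y(z))$. By \eqref{eq:sep},
\begin{align*}
 |H(z)-f_0(x)|\le CN^{-1/5}\qquad\text{whenever }|z-\tilde G(x)|<1/(2R).
\end{align*}
Let $\nu=\lceil R^5\rceil$ and $\mathsf k(z)=c_\nu(1-|z|^2/(9R^2))^\nu$, where $c_\nu$ gives $\mathsf k$ unit integral on $\{|z|\le3R\}$. The integral of $\mathsf k$ over $\{1/(2R)\le|z|\le3R\}$ is at most $C\nu^{D/2}e^{-R/36}\le N^{-1}$. So the polynomial
\begin{align*}
 \mathcal P(z)=\int_{|z'|\le2R}\mathsf k(z-z')H(z')\,\dd z'
\end{align*}
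satisfies $|\mathcal P(\tilde G(x))-f_0(x)|\le CN^{-1/5}$ for all $x$. It has degree at most $2\nu$ and coefficient sum at most $C^\nu N$. Thus $\norm{f-\mathcal P(\tilde G)}\le CN^{-1/5}$, and multiplication by $\mathcal P(\tilde G)$ has cost $C\nu j^3$.

\emph{Step 3: conclusion.}
Put $w=\sum_l\rho_l^2>0$. Every $F\in H^1$ can be written as
\begin{align*}
 F=\sum_l\Bigl(\frac{\rho_l\Rea(\bar b_lF)}w\,b_l+\frac{\Ima(\bar b_lF)}w\,\ii\rho_lb_l\Bigr).
\end{align*}
The coefficients are real, with $H^1$ norms at most $C\norm F_1$. Applying Step~2 to each of them gives $\fa(\lceil N^{6\delta}\rceil)\le CN^{-1/5}$ for all large $j$. Since $\fa$ is nonincreasing, $\fa(n)=O(n^{-1/(30\delta)})$. As $\delta$ is arbitrary, the forcing is rapidly saturating.

It remains to consider common zeros. The map $b$ is almost surely Lipschitz, and $\PP(|b(x)|\le h)\le Ch^{2m}$ for each $x$. A grid of mesh $h$ has $O(h^{-3})$ points, so for $m\ge2$ there is almost surely no common zero. For $m=1$, the nonvanishing functions form a nonempty open set, which has positive measure. The last sentence of the theorem now follows from Theorem~\ref{thm:main}, proved next.
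\end{proof}

\subsection{Proof of the main theorem}
The passage from $L^2$ to $H^1$ uses the energy equation, as in \cite{LLS}. It is shorter here because the invariant measure has $H^2$ moments.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu$ be invariant. It has all Sobolev moments by Corollary~\ref{cor:smooth}. Proposition~\ref{prop:coupling}, Theorem~\ref{thm:criterion} and \eqref{eq:lyap} give
\begin{align*}
 |P_tf(x)-\mu(f)|\le C(1+\cE(x))e^{-ct^\vartheta}
\end{align*}
for every $f:L^2\to[0,1]$ that is $1$-Lipschitz for $\varrho$. Noninteger times follow from the Markov property. Such functions determine measures, so $\mu$ is unique.

Call a quantity \emph{negligible} if it is bounded by $C(1+\cE(x))^Le^{-ct^\vartheta}$ for some $c,C,L>0$. By Kantorovich duality, for each $t$ there is a coupling of $u\sim P_t(x,\cdot)$ and $U\sim\mu$ for which $\E\varrho(u,U)$ is negligible. By H\"older's inequality and \eqref{eq:lyap}, so is $\E\norm{u-U}^2$. Interpolation gives
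\begin{align*}
 |\mathsf G(u)-\mathsf G(U)|+\bigl|\norm u_{L^4}^4-\norm U_{L^4}^4\bigr|\le C(1+\norm u_1+\norm U_1)^4\norm{u-U}^{1/4},
\end{align*}
so the left-hand side has negligible expectation. By \eqref{eq:ito},
\begin{align*}
 P_t\cE(x)-\mu(\cE)=e^{-2\gamma t}\bigl(\cE(x)-\mu(\cE)\bigr)+\int_0^te^{-2\gamma(t-r)}\bigl(P_r\mathsf G(x)-\mu(\mathsf G)\bigr)\dd r ,
\end{align*}
and this is negligible in absolute value. Hence so is $\E\norm{\nabla u}^2-\E\norm{\nabla U}^2$. Now
\begin{align*}
 \norm{\nabla(u-U)}^2=\norm{\nabla u}^2-\norm{\nabla U}^2+2(u-U,\Delta U),
\end{align*}
and $\E\norm U_2^2<\infty$. Therefore $\E\norm{u-U}_1^2$ is negligible. H\"older's inequality with the higher moments from \eqref{eq:lyap} proves \eqref{eq:main} for every finite $p$.

For the last assertion, choose $s<s'<k$. Interpolate between $H^1$ and $H^{s'}$, and use Corollary~\ref{cor:smooth}.
\end{proof}

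\appendix
\section{Analytic and tail estimates}

The first lemma records the local theory with its scale-invariant time of existence.

\begin{lemma}\label{lem:local}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $K\ge2$, $\ell\le cK^{-4}$, $\norm x_1\le K$ and $\sup_{[0,\ell]}|\omega|\le K$. Then the solution exists on $[0,\ell]$ and
\begin{align*}
 \norm u_{L^\infty H^1}+\norm u_{L^{7/2}C^\alpha}\le CK,\qquad\norm u_{L^2L^\infty}\le1 .
\end{align*}
On this set of data, $u$ depends Lipschitz continuously on $(x,\omega)$ in $L^\infty H^1$.
\item If $u$ is $K$-tame on $I$ and $|I|\le1$, then $\int_I\norm u_{L^\infty}^2\le CK^4$ and \eqref{eq:tame} holds.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_N$ have frequencies of dyadic size $N$. The Strichartz estimate \cite[Theorem~1.1]{KV}, with exponent $7/2$, reads
\begin{align*}
 \norm{e^{\ii t\Delta}f_N}_{L^{7/2}([0,1]\times\T^3)}\le CN^{1/14}\norm{f_N}.
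\end{align*}
Bernstein's inequality turns this into the bound $CN^{-1/14}\norm{f_N}_1$ in $L^{7/2}L^\infty$. As $\alpha<1/14$, the free solution is bounded in $L^{7/2}C^\alpha$ by $C\norm f_1$.

In $L^2(0,\ell;L^\infty)$, the dyadic piece is bounded by $C\min(\ell^{1/2}N^{1/2},\ell^{3/14}N^{-1/14})\norm{f_N}_1$. These bounds sum to $C\ell^{1/4}\norm f_1$. Define
\begin{align*}
 \norm u_Y=\norm u_{L^\infty H^1}+\norm u_{L^{7/2}C^\alpha}+\ell^{-1/4}\norm u_{L^2L^\infty}.
\end{align*}
By Minkowski's inequality, the Duhamel operator maps $L^1H^1$ to $Y$ with norm at most $C$. Moreover $\norm{\sN(u)}_{L^1H^1}\le C\ell^{1/2}\norm u_Y^3$, with the corresponding bound for differences. Now $z=u-B\omega$ solves
\begin{align*}
 \partial_tz=(-\gamma+\ii\Delta)(z+B\omega)-\ii\sN(z+B\omega).
\end{align*}
The contraction principle applies in a ball of radius $CK$ when $\ell^{1/2}K^2$ is small. This proves (i); uniqueness follows from \eqref{eq:crude}.

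For (ii), cover $I$ by $CK^4$ intervals as in (i). This gives both integral bounds, since $1+8/7<3$. The equation gives $\norm{u_t-u_r}_{-1}\le CK^3|t-r|^{1/3}$. Interpolation with $H^1$ yields the last estimate in \eqref{eq:tame}.
\end{proof}

The second lemma controls the excursions. Part (ii) uses the classical truncation for heavy-tailed sums \cite{Na}, and is the source of the exponent $1/4$.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $p\ge1$, $\sup_n\E K_n^p\le C_p(1+\cE(x))^{p/2}$. If $\norm x_1\le1$, then $\PP(K_n>a)\le Ce^{-ca}$ for all $n$ and $a$.
\item For each $\theta>0$ there are $R,C,c>0$ such that, for $\norm x_1\le1$ and $n\ge1$,
\begin{align*}
 \PP\Bigl(\sum_{k<n}K_k^4\one_{\{K_k>R\}}\ge\theta n\Bigr)\le C\exp(-cn^{1/4}).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a linear recursion.}
Put $V_t=(1+\cE(u_t))^{1/2}$, so that $\norm{u_t}_1\le CV_t$. By \eqref{eq:ito} and concavity,
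\begin{align*}
 \dd V\le(-\gamma V+C)\dd t+\dd\tilde{\mathsf M},\qquad\dd\langle\tilde{\mathsf M}\rangle\le CV\dd t ,
\end{align*}
for a martingale $\tilde{\mathsf M}$. Hence $\dd V\le(-\gamma V/2+C)\dd t+\dd\tilde{\mathsf M}-c\,\dd\langle\tilde{\mathsf M}\rangle$. For $t\in[k,k+1]$ put $\mathsf L_t=\int_k^te^{\gamma(r-k)/2}\dd\tilde{\mathsf M}_r$. Then
\begin{align*}
 V_t\le e^{-\gamma(t-k)/2}V_k+C+\sup_{k\le r\le k+1}\bigl(\mathsf L_r-c'\langle\mathsf L\rangle_r\bigr).
\end{align*}
By the exponential martingale inequality, the supremum exceeds $a$ with conditional probability at most $e^{-2c'a}$. The $C^{1/3}$ seminorm of $W$ on the block has Gaussian tails.

With $\lambda=e^{-\gamma/2}$, iteration therefore gives
\begin{align}\label{eq:convex}
 K_n\le\sum_{k=-1}^n(1-\lambda)\lambda^{n-k}\xi_k .
\end{align}
Here $\xi_{-1}=CV_0$. For $k\ge0$, the variable $\xi_k\ge0$ is $\cF_{k+1}$-measurable and satisfies $\E[e^{c\xi_k}\mid\cF_k]\le C$. The weights in \eqref{eq:convex} sum to at most one, so Jensen's inequality proves (i).

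\emph{Step 2: truncation.}
The function $\varphi(a)=(a^4-R^4/2)_+$ is convex, vanishes at zero, and satisfies $a^4\one_{\{a>R\}}\le2\varphi(a)$. For large $R$ we have $\varphi(\xi_{-1})=0$. By \eqref{eq:convex} and Jensen's inequality, the sum in (ii) is at most $2\sum_{0\le k<n}\zeta_k$, where $\zeta_k=\varphi(\xi_k)$.

We have $\E[\exp(c\zeta_k^{1/4})\mid\cF_k]\le C$. For large $R$, also $\E[\zeta_k\mid\cF_k]\le\theta/8$. The probability that some $\zeta_k$ with $k<n$ exceeds $n$ is at most $Cn\exp(-cn^{1/4})$.

Put $\lambda_n=\frac c2n^{-3/4}$. Since $\lambda_n(\zeta_k\wedge n)\le\frac c2\zeta_k^{1/4}$, for large $n$ we obtain
\begin{align*}
 \E\bigl[e^{\lambda_n(\zeta_k\wedge n)}\mid\cF_k\bigr]\le1+\lambda_n\theta/8+C\lambda_n^2\le e^{\lambda_n\theta/4}.
\end{align*}
Markov's inequality gives
\begin{align*}
 \PP\Bigl(\sum_{k<n}(\zeta_k\wedge n)\ge\theta n/2\Bigr)\le e^{-\lambda_n\theta n/4}=\exp(-c\theta n^{1/4}/8),
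\end{align*}
which proves (ii).
\end{proof}

\end{document}
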